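\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\GF}{GF}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\textbf{Group Splitting with Applications to \\
Nonbinary Double-Error-Correcting Codes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
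We study the least redundancy of a $q$-ary code of length $n$ and minimum Hamming distance $d$, where $q$ and $d$ are fixed. The Hamming bound requires about $\lfloor (d-1)/2\rfloor\log_q n$ check symbols. This was known to be asymptotically attainable at $d=4$ only for $q=2$, and at $d=5$ only for $q\leq 4$.

We show that it is attainable at both distances over every alphabet. In particular, the optimal redundancy for correcting two errors is $(2+o(1))\log_q n$, where the previous general coefficient was $7/3$. We also obtain the coefficient $17/6$ for $d=6$, and $d-3$ for every $d\geq 4$, which improves the known bounds for large alphabets. The codes come from splitting an Abelian group by an interval of integers. They are nonlinear, and for $d=4$ and $q\geq 3$ no linear code can match them.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many memories store symbols rather than bits. A multi-level cell holds one of $q$ values, and a byte-organized memory tends to lose a whole byte at a time. Blocks are long while errors are few, and so the basic cost of protection is the number of check symbols needed for a fixed minimum distance $d$ as the length $n$ grows.

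Let $A_q(n,d)$ be the largest size of a $q$-ary code of length $n$ and minimum distance at least $d$. The redundancy $n-\log_q A_q(n,d)$ has order $\log n$, and the problem is to find the coefficient
\[\rho(q,d)=\limsup_{n\to\infty}\frac{n-\log_q A_q(n,d)}{\log_q n}.\]
The Hamming bound gives $\rho(q,d)\geq\lfloor (d-1)/2\rfloor$. Equality holds for $d=3$, and by the BCH construction it holds for all $d$ when $q=2$. For a prime power $q$, extended BCH codes give $\rho(q,d)\leq\lceil (d-2)(q-1)/q\rceil$, which is $d-2$ when $q$ is large.

Closing this gap is a long-standing problem, even for two errors. It is known that $\rho(3,5)=\rho(4,5)=2$ (see \cite{DumZin78} and the survey in \cite{YekDum04}). For larger $q$, Dumer \cite{Dum95} proved $\rho(q,5)\leq 7/3$ and $\rho(q,6)\leq 3$. Better bounds at $d=6$ are known for $q=3,4$, among them $\rho(4,6)\leq 17/6$ \cite{FenWuRao98}. At $d=4$ the bounds come from large caps \cite{EdeBie99}. They are about $1.38$ for $q=3$ and approach $3/2$ as $q$ grows. For general $d$, Yekhanin and Dumer \cite{YekDum04} proved $\rho(q,d)\leq d-3+\frac{1}{d-2}$.

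All of these codes are linear over a finite field, and this has a price. An error value is then an arbitrary field element, in a characteristic which does not grow with $n$. At $d=4$ the cap-set theorem \cite{EllGij17} shows that such codes cannot reach the Hamming bound for any $q\geq 3$.

We take a different route, suggested by codes for limited-magnitude errors. Following \cite{Ste84,HicSte86}, Schwartz \cite{Sch12} corrects a single such error by \emph{splitting} a finite Abelian group: the error values form an interval of integers, and the code is the kernel of a homomorphism from $\Z^n$ to the group. Over the alphabet $\{0,\dots,q-1\}$ every error has limited magnitude. We may therefore use splitting for the Hamming metric, with a group whose characteristic is far larger than $q$. The error values become a fixed finite set of integers, and real convexity can be used against them. We prove that for every integer $q\geq 2$,
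\[\rho(q,4)=1\qquad\text{and}\qquad\rho(q,5)=2,\]
and also that $\rho(q,6)\leq 17/6$ and $\rho(q,d)\leq d-3$ for all $d\geq 4$. Table~\ref{tab:bounds} compares these with the best earlier bounds we are aware of.

\begin{table}[ht]
\caption{Bounds on $\rho(q,d)$ for large $q$}
\label{tab:bounds}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c}
$d$ & Lower bound & Earlier upper bound & This paper\\ \hline
$4$ & $1$ & $\approx 3/2$ \cite{EdeBie99} & $1$\\
$5$ & $2$ & $7/3$ \cite{Dum95} & $2$\\
$6$ & $2$ & $3$ \cite{Dum95} & $17/6$\\
$\geq 7$ & $\lfloor (d-1)/2\rfloor$ & $d-3+\frac{1}{d-2}$ \cite{YekDum04} & $d-3$
\end{tabular}
\end{table}

Several ingredients have earlier sources. Integer check sums go back to \cite{VarTen65}, and were used for nonlinear codes of small Hamming distance in \cite{LiuXin23}. The plan of starting from a BCH-like code of distance $d-1$ and then removing its lightest words is that of \cite{YekDum04}, where a norm form does the removal. We use instead the sphere construction of Behrend \cite{Beh46}. Ruzsa \cite{Ruz93} combined Behrend sets with a parabola modulo a prime to avoid a single linear equation in four variables, and related constructions appear in \cite{LazVer03,TimVer15}. A code must avoid all equations with small coefficients at once, and in more variables when $d>5$. To achieve this we choose a prime whose Frobenius automorphism is complex conjugation, and carry out Behrend's construction in a real number field.

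Section~\ref{sec:prelim} sets up the notation and reduces the coding problem to group splitting. Section~\ref{sec:const} contains the constructions. The resulting bounds are derived in Section~\ref{sec:bounds}, and Section~\ref{sec:conc} lists what remains open.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Codes via Group Splitting}

Throughout, $q\geq 2$ and $d\geq 4$ are fixed integers, and
\[k=q-1,\qquad w=d-1,\qquad M=\{-k,\dots,k\}\setminus\{0\}.\]
We call $M$ the \emph{multiplier set}. All constants, including those implied by $O(\cdot)$ and by the words ``sufficiently large'', may depend on $q$ and $d$ only.

\begin{definition}
\label{def:splitter}
Let $G$ be a finite Abelian group. A sequence $s_1,\dots,s_n\in G$ is a \emph{$w$-splitter} if
\[c_1s_{i_1}+\dots+c_vs_{i_v}\neq 0\]
for all $1\leq v\leq w$, all distinct $i_1,\dots,i_v$, and all $c_1,\dots,c_v\in M$.
\end{definition}

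A $2$-splitter is a splitter set in the sense of \cite{Sch12} for any quasi-cross whose two arm lengths add up to $k$. Larger values of $w$ correspond to the modular $B_h$ sequences discussed there. Any subsequence of a $w$-splitter is again a $w$-splitter.

\begin{lemma}
\label{lem:code}
If $G$ has a $w$-splitter of length $n$, then $A_q(n,d)\geq q^n/\abs{G}$.
\end{lemma}
\begin{IEEEproof}
Define $\phi:\Z^n\to G$ by $\phi(z)=\sum_i z_is_i$. Some value of $\phi$ is taken by at least $q^n/\abs{G}$ words of $\{0,\dots,k\}^n$. The difference of two distinct such words lies in $\ker\phi$, and its non-zero entries are in $M$. By Definition~\ref{def:splitter} it has at least $w+1=d$ non-zero entries.
\end{IEEEproof}

\begin{example}
\label{ex:ap}
Let $q=3$ and $d=4$, let $p$ be an odd prime, and let $X\subseteq\Z_p$. Consider the elements $(1,x)\in\Z_7\times\Z_p$, $x\in X$. In a vanishing combination of at most three of them, the first coordinate forces the multipliers to sum to zero. Up to order and sign they are then $(1,-1)$, $(2,-2)$, or $(1,1,-2)$. Hence we have a $3$-splitter exactly when $X$ contains no non-trivial three-term arithmetic progression.
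\end{example}

\subsection{Splitters and Configurations}

The progressions of Example~\ref{ex:ap} generalize as follows.

\begin{definition}
\label{def:conf}
A \emph{configuration} in a field is a tuple $(x_1,\dots,x_w)$ of distinct elements for which there is $c\in M^w$, with $c_1+\dots+c_w=0$ in $\Z$, such that
\begin{equation}
\label{eq:moments}
\sum_{j=1}^{w}c_jx_j^e=0\qquad\text{for all } 0\leq e\leq w-2.
\end{equation}
Its \emph{ratio} is $(x_3-x_1)/(x_2-x_1)$.
\end{definition}

By the binomial theorem, a map $x\mapsto\alpha x+\beta$ with $\alpha\neq 0$ takes a configuration to a configuration with the same $c$ and the same ratio.

\subsection{Number Fields and Finite Fields}

We use the Chebotarev density theorem in the following form (see \cite{LagOdl77}). Let $K/\Q$ be a finite Galois extension with ring of integers $\cO_K$, and let $\tau$ be an automorphism of $K$. Then a set of primes $p$ of positive natural density has this property: there is a prime ideal $\fP$ of $\cO_K$ above $p$ with
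\begin{equation}
\label{eq:frob}
\tau(\xi)\equiv\xi^p\pmod{\fP}\qquad\text{for all }\xi\in\cO_K.
\end{equation}
A set of primes of positive natural density meets $[y,2y]$ for every sufficiently large $y$.

We also use Moore's determinant \cite[Lemma~3.51]{LidNie97}. If $u_1,\dots,u_r$ lie in an extension of $\GF(p)$ and are linearly independent over $\GF(p)$, then the matrix $(u_l^{p^e})$, with $0\leq e<r$ and $1\leq l\leq r$, is non-singular. By applying a power of the Frobenius map, the same holds for any $r$ consecutive values of $e$.

\section{Constructions of Splitters}
\label{sec:const}

We first find, for suitable primes $p$, a subset of $\GF(p)$ of size $p^{1-o(1)}$ which contains no configuration. We then turn it into a $w$-splitter for every $w$, and finally give a better construction for $w=5$.

\subsection{The Ratios of Configurations}

The first lemma says that configurations have only finitely many ratios, and that these do not depend on $p$.

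\begin{lemma}
\label{lem:ratio}
There is a non-constant $F\in\Z[z]$, with $F(0)F(1)\neq 0$, such that for all sufficiently large primes $p$ the ratio of every configuration in $\GF(p)$ is a root of $F$ modulo $p$.
\end{lemma}
\begin{IEEEproof}
Fix $c\in M^w$ with zero sum. After an affine map we may assume $x_1=0$ and $x_2=1$, so that the ratio is $x_3$. With this substitution, let
\[f_e=\sum_{j=1}^w c_jx_j^e,\qquad \Delta=\prod_{i<j}(x_j-x_i),\]
viewed as polynomials in $x_3,\dots,x_w$. Let $V\subseteq\C^{w-1}$ be the set of all $(x_3,\dots,x_w,y)$ satisfying
\[f_1=\dots=f_{w-2}=0,\qquad y\Delta=1.\]
The Jacobian matrix of $f_1,\dots,f_{w-2}$ with respect to $x_3,\dots,x_w$ has entries $ec_jx_j^{e-1}$. Its determinant is
\[(w-2)!\,\prod_{j=3}^{w}c_j\prod_{3\leq i<j\leq w}(x_j-x_i),\]
which does not vanish on $V$. By the inverse function theorem every point of $V$ is isolated. Being an algebraic set, $V$ is therefore finite. It is defined over $\Q$, and so its points have algebraic coordinates.

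Let $F_c\in\Z[z]$ be the product of the minimal polynomials of the values of $x_3$ on $V$, with denominators cleared. If $V$ is empty, take $F_c=1$. Since $x_3\notin\{0,1\}$ on $V$, we have $F_c(0)F_c(1)\neq 0$. By the Nullstellensatz, a power of $F_c(x_3)$ lies in the ideal generated over $\Q$ by $f_1,\dots,f_{w-2}$ and $y\Delta-1$. Thus there are positive integers $\nu$ and $h$ such that $\nu F_c(x_3)^h$ lies in the ideal they generate over $\Z$. If $p\nmid\nu$, reducing this identity modulo $p$ shows that $F_c$ vanishes at the ratio of every configuration in $\GF(p)$ with multipliers $c$.

There are finitely many $c$, and we take $F=(z-2)\prod_cF_c$. The first factor only ensures that $F$ has a real root.
\end{IEEEproof}

A sphere in $\R^m$ contains no three collinear points, so Behrend's method can exclude a real ratio. It says nothing about a non-real one. We remove the non-real ratios by the choice of $p$.

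Let $a$ be the leading coefficient of $F$, let $\Lambda$ be the set of its real roots, and let $K\subseteq\C$ be its splitting field. Let $\cO$ be the ring of integers of $K\cap\R$. For every root $\lambda$ of $F$ the number $a\lambda$ is an algebraic integer, so $a\lambda\in\cO$ for $\lambda\in\Lambda$.

\begin{lemma}
\label{lem:prime}
There is a set $\cP$ of primes, of positive natural density, with the following property. For each $p\in\cP$ there is a surjective ring homomorphism $\pi:\cO\to\GF(p)$ such that every configuration in $\GF(p)$ satisfies
\begin{equation}
\label{eq:three}
a(x_3-x_1)=\pi(a\lambda)(x_2-x_1)
\end{equation}
for some $\lambda\in\Lambda$.
\end{lemma}
\begin{IEEEproof}
Since $K/\Q$ is Galois, complex conjugation restricts to an automorphism $\tau$ of $K$. Take the primes $p$ for which some $\fP$ satisfies \eqref{eq:frob}. Discard those which are too small for Lemma~\ref{lem:ratio}, and those which divide the norm of $a\lambda-\tau(a\lambda)$ for some non-real root $\lambda$ of $F$. Only finitely many primes are discarded, and we let $\cP$ consist of the rest.

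Let $p\in\cP$. Every $\xi\in\cO$ is fixed by $\tau$, and so $\xi^p\equiv\xi\pmod{\fP}$. Hence reduction modulo $\fP$ maps $\cO$ onto the prime field $\GF(p)$. This is the map $\pi$.

Let the integer $z$ represent the ratio of a configuration. We have
\[\prod_{\lambda}(az-a\lambda)=a^{\deg F-1}F(z)\equiv 0\pmod{\fP},\]
where the product is over the roots of $F$ with multiplicity. Thus $az\equiv a\lambda\pmod{\fP}$ for some root $\lambda$, and
\[\tau(a\lambda)\equiv(a\lambda)^p\equiv(az)^p\equiv az\equiv a\lambda\pmod{\fP}.\]
It follows that $p$ divides the norm of $a\lambda-\tau(a\lambda)$. By the definition of $\cP$, the root $\lambda$ is real, and \eqref{eq:three} holds.
\end{IEEEproof}

\begin{example}
\label{ex:four}
Take $d=5$, so $w=4$. Setting $x_1=0$, $x_2=1$ and eliminating $x_4$ from \eqref{eq:moments}, we find that the ratio satisfies
\[c_3(c_3+c_4)z^2+2c_2c_3z+c_2(c_2+c_4)=0.\]
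The discriminant is $4c_1c_2c_3c_4$. The multipliers $(1,-1,2,-2)$ give the ratio $3/4$, which exists modulo every large prime. The multipliers $(2,2,-1,-3)$ give $(1\pm\sqrt{3})/2$, and $(1,1,1,-3)$ give the non-real ratios $(1\pm\sqrt{-3})/2$. If $p\equiv-1\pmod{8\cdot k!}$, then by quadratic reciprocity $c_1c_2c_3c_4$ is a square modulo $p$ exactly when it is positive. For these primes, which Dirichlet's theorem supplies, only the real ratios survive.
\end{example}

\subsection{Sets without Configurations}

Let $D=[K\cap\R:\Q]$, and fix a $\Z$-basis $\omega_1,\dots,\omega_D$ of $\cO$. For $\xi\in\cO$, let $\norm{\xi}$ be the largest absolute value of a complex conjugate of $\xi$. This function is subadditive and submultiplicative. The norm of $\xi$ is an integer of absolute value at most $\norm{\xi}^D$. Since $\ker\pi$ is an ideal of index $p$, for $\xi\neq 0$ and any positive integer $b$ we get
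\begin{equation}
\label{eq:size}
\begin{aligned}
\xi\in b\cO\ &\Longrightarrow\ \norm{\xi}\geq b,\\
\pi(\xi)=0\ &\Longrightarrow\ \norm{\xi}\geq p^{1/D}.
\end{aligned}
\end{equation}
Fix an integer
\[\gamma\geq\Bigl(\abs{a}+\max_{\lambda\in\Lambda}\norm{a\lambda}\Bigr)\sum_{i=1}^D\norm{\omega_i}.\]

\begin{construction}
\label{con:sphere}
Let $p\in\cP$ be sufficiently large, and set
\[m=\bigl\lceil\sqrt{\ln p}\,\bigr\rceil,\qquad
B=\left\lfloor\frac{p^{1/(Dm)}}{2\gamma}\right\rfloor,\qquad b=2\gamma B.\]
The set of digits is
\[\cD=\Bigl\{\sum_{i=1}^Dz_i\omega_i ~\Big|~ z_i\in\Z,\ 0\leq z_i<B\Bigr\}.\]
For $\xi=(\xi_0,\dots,\xi_{m-1})\in\cO^m$ define
\[\psi(\xi)=\pi\Bigl(\sum_{l=0}^{m-1}\xi_lb^l\Bigr),\qquad
R(\xi)=\sum_{l=0}^{m-1}\xi_l^2.\]
Let $\Sigma$ be a largest subset of $\cD^m$ on which $R$ is constant, and let $X=\psi(\Sigma)$.
\end{construction}

\begin{theorem}
\label{th:free}
The set $X\subseteq\GF(p)$ of Construction~\ref{con:sphere} contains no configuration, and $\abs{X}\geq p\,e^{-C\sqrt{\ln p}}$ for a constant $C$.
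\end{theorem}
\begin{IEEEproof}
Since $p^{1/(Dm)}\to\infty$, we have $B\geq 1$ and $b\geq 2$. Also $b^m\leq p^{1/D}$. We first show that for $\eta\in\cO^m$,
\begin{equation}
\label{eq:carry}
\psi(\eta)=0\ \text{ and }\ \max_l\norm{\eta_l}\leq b/2\quad\Longrightarrow\quad\eta=0.
\end{equation}
Indeed,
\[\Bigl\|\sum_l\eta_lb^l\Bigr\|\leq\frac{b}{2}\cdot\frac{b^m-1}{b-1}<b^m\leq p^{1/D},\]
and so $\sum_l\eta_lb^l=0$ by \eqref{eq:size}. If $\eta\neq 0$, its first non-zero entry then lies in $b\cO$. This contradicts \eqref{eq:size}, and \eqref{eq:carry} follows.

The difference of two digits $\delta,\delta'$ satisfies
\begin{equation}
\label{eq:digit}
\norm{\delta-\delta'}\leq B\sum_i\norm{\omega_i}\leq\gamma B=b/2.
\end{equation}
By \eqref{eq:carry}, $\psi$ is injective on $\cD^m$, and so $\abs{X}=\abs{\Sigma}$. For large $p$ we have $B\geq p^{1/(Dm)}/(4\gamma)$, whence
\[\abs{\cD^m}=B^{Dm}\geq p\,(4\gamma)^{-Dm}.\]
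For $\xi\in\cD^m$, the coordinates of $R(\xi)$ in the basis $\omega_1,\dots,\omega_D$ are integers of absolute value $O(mB^2)$. Since $B^D\leq p^{1/m}$, the function $R$ takes $O(m^Dp^{2/m})$ values on $\cD^m$. Both this number and $(4\gamma)^{Dm}$ are $e^{O(\sqrt{\ln p})}$. The bound on $\abs{X}$ follows by the pigeonhole principle.

Now assume $X$ contains a configuration. Write its first three entries as $\psi(\xi)$, $\psi(\xi')$, $\psi(\xi'')$, with $\xi,\xi',\xi''\in\Sigma$ distinct. By Lemma~\ref{lem:prime} there is $\lambda\in\Lambda$ such that the vector
\[\eta=a(\xi''-\xi)-a\lambda(\xi'-\xi)\in\cO^m\]
satisfies $\psi(\eta)=0$. The first inequality in \eqref{eq:digit} and the choice of $\gamma$ give $\norm{\eta_l}\leq\gamma B=b/2$ for all $l$. Hence $\eta=0$ by \eqref{eq:carry}, that is,
\[\xi''=(1-\lambda)\xi+\lambda\xi'.\]
Since $\cO\subseteq\R$, this is an equation in $\R^m$, and $R$ is the squared Euclidean length. Expanding gives
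\[R(\xi'')=(1-\lambda)R(\xi)+\lambda R(\xi')-\lambda(1-\lambda)R(\xi'-\xi).\]
As $R$ is constant on $\Sigma$, we get $\lambda(1-\lambda)R(\xi'-\xi)=0$. But $\lambda\notin\{0,1\}$ and $\xi'\neq\xi$, a contradiction.
\end{IEEEproof}

\begin{corollary}
\label{cor:free}
For every sufficiently large $n$ there are a prime $p>k$ with $p\leq n\,e^{O(\sqrt{\ln n})}$, and a set $X\subseteq\GF(p)$ with $\abs{X}\geq n$ which contains no configuration.
\end{corollary}
\begin{IEEEproof}
Let $y=n\,e^{2C\sqrt{\ln n}}$ and choose $p\in\cP\cap[y,2y]$. For large $n$ we have $\ln p\leq 4\ln n$, and Theorem~\ref{th:free} gives $\abs{X}\geq y\,e^{-2C\sqrt{\ln n}}=n$.
\end{IEEEproof}

\subsection{Construction of $w$-Splitters}

\begin{construction}
\label{con:general}
Let $p>k$ be a prime, and let $X\subseteq\GF(p)$ contain no configuration. Set $G=\Z_{wk+1}\times\GF(p)^{w-2}$ and
\[s_x=(1,x,x^2,\dots,x^{w-2})\in G,\qquad x\in X.\]
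\end{construction}

\begin{theorem}
\label{th:general}
The elements $s_x$ of Construction~\ref{con:general} form a $w$-splitter of length $\abs{X}$ in a group of order $(wk+1)p^{w-2}$.
\end{theorem}
\begin{IEEEproof}
Assume $\sum_{j=1}^vc_js_{x_j}=0$, with $1\leq v\leq w$, distinct $x_j\in X$, and $c_j\in M$. The integer $\sum_jc_j$ is divisible by $wk+1$ and has absolute value at most $wk$, so it is zero. Together with the other coordinates this gives $\sum_jc_jx_j^e=0$ for $0\leq e\leq w-2$.

If $v\leq w-1$, the Vandermonde determinant forces every $c_j$ to vanish modulo $p$, which is impossible since $p>k$. If $v=w$, then $(x_1,\dots,x_w)$ is a configuration in $X$, which is impossible as well.
\end{IEEEproof}

We note that the first coordinate plays the role of an overall parity check, but costs only a constant factor in $\abs{G}$. This is possible because the multipliers are small integers. With arbitrary multipliers from $\GF(p)$ it would cost a factor of $p$, and any $w$ distinct points would satisfy \eqref{eq:moments} for some choice of multipliers.

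\subsection{Construction of $5$-Splitters}

For $w=5$ we can do better by taking the locators from an extension field. The use of norms to subfields follows \cite{Dum95,YekDum04}. The argument with Moore's determinant is the usual one for rank-metric codes \cite{Gab85}.

\begin{construction}
\label{con:five}
Let $w=5$, let $p>k$ be a prime, and let $X\subseteq\GF(p)$ contain no configuration. Fix a basis of $\GF(p^6)$ over $\GF(p)$, and let $Y\subseteq\GF(p^6)$ consist of the elements all of whose coordinates lie in $X$. Set
\[G=\Z_{5k+1}\times\GF(p^6)^2\times\GF(p^3)\times\GF(p^2),\]
and for $x\in Y$ let
\[s_x=\bigl(1,\ x,\ x^{p^2+1},\ x^{p^3+1},\ x^{p^4+p^2+1}\bigr).\]
\end{construction}

The last two entries are the norms of $x$ to $\GF(p^3)$ and to $\GF(p^2)$, so $s_x\in G$.

\begin{theorem}
\label{th:five}
The elements $s_x$ of Construction~\ref{con:five} form a $5$-splitter of length $\abs{X}^6$ in a group of order $(5k+1)p^{17}$.
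\end{theorem}
\begin{IEEEproof}
Assume $\sum_{j=1}^vc_js_{x_j}=0$, with $1\leq v\leq 5$, distinct $x_j\in Y$, and $c_j\in M$. As before $\sum_jc_j=0$ in $\Z$, and so $v\geq 2$. We first show that the $x_j$ lie on a line over $\GF(p)$.

Let $y_j=x_j-x_v$. Then $\sum_jc_jy_j=0$ and $y_v=0$, so the $y_j$ span a $\GF(p)$-space of dimension $r\leq v-2\leq 3$. Since the $x_j$ are distinct, $r\geq 1$. Choose a basis $u_1,\dots,u_r$ of this space, and write
\[y_j=\sum_{l=1}^r\alpha_{jl}u_l,\qquad
\mu_{ll'}=\sum_{j=1}^vc_j\alpha_{jl}\alpha_{jl'}\in\GF(p).\]
The sums $\sum_jc_j$, $\sum_jc_jx_j$ and $\sum_jc_jx_j^{p^e}$ all vanish. Hence, for $e=2,3$,
\[\sum_jc_jy_j^{p^e+1}=\sum_jc_jx_j^{p^e+1}=0.\]
Raising the equation for $e=2$ to the power $p^4$ gives $\sum_jc_jy_j^{p^4+1}=0$. In terms of the basis,
\[\sum_{l'=1}^r\Bigl(\sum_{l=1}^r\mu_{ll'}u_l\Bigr)u_{l'}^{p^e}=0,\qquad e=2,3,4.\]
As $r\leq 3$, Moore's determinant shows that each inner sum is zero. The $u_l$ are independent, so $\mu_{ll'}=0$ for all $l,l'$.

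Give $\GF(p)^v$ the bilinear form $\sum_jc_jz_jz_j'$, which is non-degenerate since $p>k$. Consider the all-ones vector and the $r$ vectors $(\alpha_{1l},\dots,\alpha_{vl})$. The latter are linearly independent and end in $0$, so all $r+1$ vectors are independent. The form vanishes on their span, because $\sum_jc_j=0$, $\sum_jc_jy_j=0$ and $\mu_{ll'}=0$. A subspace contained in its own orthogonal complement has dimension at most $v/2$. Thus $r+1\leq 5/2$, and $r=1$.

We may now write $x_j=x_v+\alpha_ju$, with $u\neq 0$ and distinct $\alpha_j\in\GF(p)$, and we have shown that $\sum_jc_j\alpha_j^e=0$ for $e=0,1,2$. The last entry of $s_{x_j}$ is
\[\prod_{e\in\{0,2,4\}}\bigl(x_v^{p^e}+\alpha_ju^{p^e}\bigr).\]
This is a cubic polynomial in $\alpha_j$ with leading coefficient $u^{p^4+p^2+1}\neq 0$. Therefore $\sum_jc_j\alpha_j^3=0$ as well.

The Vandermonde determinant rules out $v\leq 4$, so $(\alpha_1,\dots,\alpha_5)$ is a configuration. Choose a coordinate in which $u$ is non-zero. The entries of $x_1,\dots,x_5$ in this coordinate are an image of $(\alpha_1,\dots,\alpha_5)$ under an invertible affine map. They form a configuration in $X$, a contradiction.
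\end{IEEEproof}

\section{Bounds on the Redundancy of Nonbinary Codes}
\label{sec:bounds}

We now read off the bounds on $A_q(n,d)$. We then compare them with what linear codes can achieve, and return to limited-magnitude errors.

\subsection{Codes in the Hamming Metric}

\begin{theorem}
\label{th:main}
For all fixed integers $q\geq 2$ and $d\geq 4$,
\[A_q(n,d)\geq\frac{q^n}{n^{d-3}}\,e^{-O(\sqrt{\ln n})},\]
and
\[A_q(n,6)\geq\frac{q^n}{n^{17/6}}\,e^{-O(\sqrt{\ln n})}.\]
\end{theorem}
\begin{IEEEproof}
Corollary~\ref{cor:free} and Theorem~\ref{th:general} give a $w$-splitter of length $n$ in a group of order at most $n^{w-2}e^{O(\sqrt{\ln n})}$. Since $w-2=d-3$, the first bound follows from Lemma~\ref{lem:code}.

For the second, apply Corollary~\ref{cor:free} with $w=5$ and with $\lceil n^{1/6}\rceil$ in place of $n$. Theorem~\ref{th:five} gives a $5$-splitter of length $n$ in a group of order at most $n^{17/6}e^{O(\sqrt{\ln n})}$, and we use Lemma~\ref{lem:code} again.
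\end{IEEEproof}

\begin{corollary}
\label{cor:main}
For every integer $q\geq 2$,
\begin{align*}
n-\log_qA_q(n,4)&=\log_qn+O(\sqrt{\ln n}),\\
n-\log_qA_q(n,5)&=2\log_qn+O(\sqrt{\ln n}).
\end{align*}
In particular, $\rho(q,4)=1$ and $\rho(q,5)=2$.
\end{corollary}
\begin{IEEEproof}
With $t=\lfloor(d-1)/2\rfloor$, the Hamming bound gives $A_q(n,d)\leq q^n/\binom{n}{t}$. For $d=4$ and $d=5$ we have $t=d-3$, and Theorem~\ref{th:main} supplies the matching lower bound.
\end{IEEEproof}

\subsection{Restrictions on Linear Codes}

Ellenberg and Gijswijt \cite{EllGij17} proved the following. Let $q$ be a prime power, and let $\beta_1,\beta_2,\beta_3\in\GF(q)$ be non-zero with sum zero. There is $1<\theta<q$ such that any subset of $\GF(q)^r$ in which $\beta_1h_1+\beta_2h_2+\beta_3h_3=0$ forces $h_1=h_2=h_3$ has size $O(\theta^r)$. Together with Corollary~\ref{cor:main}, this separates linear from unrestricted codes.

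\begin{corollary}
\label{cor:linear}
For every prime power $q\geq 3$ there is $\varepsilon>0$ such that, for all sufficiently large $n$, every linear code over $\GF(q)$ of length $n$ and distance at least $4$ has at most $n^{-\varepsilon}A_q(n,4)$ codewords.
\end{corollary}
\begin{IEEEproof}
Since $q\geq 3$, suitable $\beta_1,\beta_2,\beta_3$ exist. Let the code have redundancy $r$. Any three columns of its parity-check matrix are linearly independent, so three distinct columns cannot solve the equation. If two of $h_1,h_2,h_3$ coincide in a solution, then all three do. Hence $n=O(\theta^r)$, and the code has $q^{n-r}=O(q^nn^{-\ln q/\ln\theta})$ codewords. By Corollary~\ref{cor:main}, any $0<\varepsilon<\ln q/\ln\theta-1$ will do.
\end{IEEEproof}

\subsection{Lattice Packings}

The same splitters apply to two errors in the channel of \cite{Sch12}. Fix integers $k_+,k_-\geq 0$, not both zero. Let $E\subseteq\Z^n$ consist of the vectors with at most two non-zero entries, all entries lying between $-k_-$ and $k_+$.

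\begin{corollary}
\label{cor:lattice}
There is a lattice packing of $\Z^n$ by $E$ of density at least $e^{-O(\sqrt{\ln n})}$.
\end{corollary}
\begin{IEEEproof}
Take $k=k_++k_-$ and $w=4$, and let $\phi$ be the homomorphism defined by the splitter of Construction~\ref{con:general}. The difference of two vectors of $E$ has at most four non-zero entries, all in $M$. Thus $\phi$ is injective on $E$, and $\ker\phi$ is a packing. Its density is at least $\abs{E}/\abs{G}\geq\binom{n}{2}/\abs{G}$, and by Corollary~\ref{cor:free} we may take $\abs{G}\leq n^2e^{O(\sqrt{\ln n})}$.
\end{IEEEproof}

\section{Conclusion}
\label{sec:conc}

We treated symbol errors as integer errors of limited magnitude, and corrected them by splitting a group of large characteristic. The lightest words of the resulting BCH-like code have finitely many shapes. The choice of the prime removes the non-real shapes, and a sphere removes the real ones. This determines the asymptotic redundancy of codes of distance $4$ and $5$ over every alphabet, and lowers the known upper bound at every larger distance when the alphabet is large.

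We have not determined $\rho(q,d)$ for $d\geq 6$. The first open case for general $q$ is $2\leq\rho(q,6)\leq 17/6$. If one more check is dropped from Construction~\ref{con:general}, the shapes form a curve rather than a finite set, and Lemma~\ref{lem:ratio} no longer applies.

We also do not know whether the term $O(\sqrt{\ln n})$ in Corollary~\ref{cor:main} can be made a constant for every $q$. For $d=4$ and $q\geq 3$, Construction~\ref{con:general} cannot achieve this: its set $X$ has no three-term progression, so $\abs{X}=o(p)$ by Roth's theorem. For $d=5$ the question is closely related to the conjecture of Lazebnik and Verstra\"ete \cite{LazVer03} on $k$-fold Sidon sets.

\end{document}
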